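# A Lanford theorem in one dimension: hard rods with weakly broken integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binary collisions of identical particles on a line only permute velocities, so irreversibility must come from three-body collisions. We study hard rods at positive packing fraction with a small three-body hard core. The dynamics is a deterministic, reversible billiard. We prove that its empirical measure converges to a solution of generalized hydrodynamics with a cubic Boltzmann collision term. This holds for short times for data of any size, and for all times for small data.

## 1. Introduction

### Previous results

In dimension $d\ge2$, the Boltzmann equation was derived by Lanford [1] for short times and by Illner and Pulvirenti [2] globally near vacuum. Deng, Hani and Ma [3] reached the whole lifespan of a regular solution. For potentials, see Deng, Jiang and Wu [4] and the independent work discussed there. Ampatzoglou and Pavlović [5] introduced collisions triggered by a *ternary distance* and derived a cubic Boltzmann equation. This was extended to mixed and higher-order collisions in [6, 7]. All these theorems require $d\ge2$.

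In dimension one, Boldrighini, Dobrushin and Sukhov [8] proved that pure hard rods obey a reversible equation, now called generalized hydrodynamics (GHD). Physicists predict that weakly breaking integrability adds a Boltzmann collision term to GHD [9, 10]. One-dimensional Boltzmann equations with three-body collisions go back at least to Ma [11]. The existing derivations are formal or start from stochastic dynamics, as in [12, 13]. To my knowledge, no nonlinear Boltzmann equation has been derived from reversible deterministic particle dynamics on the line. We give such a derivation.

### The model

Let $P$ be the orthogonal projection of $\mathbb R^3$ onto $\{x_1+x_2+x_3=0\}$. Let $\mathbb S$ be the unit circle of this plane, with arc length $dn$. Put $R_nw=w-2(n\cdot w)n$ and

$$Q(f)(w_1)=\frac12\int_{\mathbb R^2}\int_{\mathbb S}(n\cdot w)_-\Big[\prod_{k=1}^3f\big((R_nw)_k\big)-\prod_{k=1}^3f(w_k)\Big]\,dn\,dw_2\,dw_3 .$$

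Fix $\alpha\ge0$. Consider rods of unit mass and length $\alpha/\mu$, with centres $q_1\le\dots\le q_N$ and spacings $\delta_i=q_{i+1}-q_i-\alpha/\mu$. They move freely, with specular reflection at the boundary of the region

$$\delta_i\ge0,\qquad \delta_i^2+\delta_i\delta_{i+1}+\delta_{i+1}^2\ge\tfrac32\varepsilon^2,\qquad\text{where }\sqrt3\,\mu^2\varepsilon=1.\tag{1}$$

For the initial state, take a Poisson process $(y_i,v_i)$ of intensity $\mu f_0$, set

$$q_i=y_i+\frac{\alpha}{2\mu}\sum_j\operatorname{sgn}(y_i-y_j),\tag{2}$$

and condition on (1). Correspondingly, the *dilation* of a density $f(y,v)$ is its image under $(y,v)\mapsto(q_f(y),v)$, where

$$q_f(y)=y+\frac\alpha2\iint\operatorname{sgn}(y-y')f(y',v')\,dy'dv'.$$

**Theorem.** For each $\beta>0$ there is $c_\beta>0$ with the following property. Let $f_0$ be continuous, with $0\le f_0\le Me^{-3\beta(y^2+v^2)}$, and suppose that

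$$M^2\,\frac{T}{1+T}\le c_\beta .$$

1. The equation $\partial_tf+v\partial_yf=Q(f)$, $f(0)=f_0$, has exactly one weak solution on $[0,T]$ that is bounded by a Gaussian in $(y,v)$.

2. The dilation $F(t)$ of $f(t)$ is a weak solution of
$$\partial_tF+\partial_q\Big(\frac{v-\alpha j}{1-\alpha\rho}\,F\Big)=\frac{Q(F)}{(1-\alpha\rho)^2},\qquad \rho=\int F\,dv,\quad j=\int vF\,dv.\tag{3}$$

3. For every $t\le T$ and every bounded continuous $\varphi$, as $\mu\to\infty$,
$$\frac1\mu\sum_i\varphi(q_i(t),v_i(t))\longrightarrow\iint\varphi\,F(t)\,dq\,dv\quad\text{in probability.}$$

If $M^2\le c_\beta$, the theorem holds for all times. Since $\alpha$ is unrestricted, the packing fraction $\alpha\rho$ can be arbitrarily close to 1. The left side of (3) is the equation of [8]. Large data at long times are not covered.

The collision term is dissipative. For smooth $G(v)$ lying between two Gaussians, the usual symmetrization gives $\int Q(G)\log G\le0$. Equality forces $\sum_k\log G(w_k)$ to be invariant under rotations about $(1,1,1)$. Differentiating shows that any three points of the graph of $(\log G)'$ are collinear, so $G$ is Maxwellian.

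### Method

From [5] we take the idea of treating a triple encounter as one hard-sphere collision in the space of relative positions, together with its scaling. We use the symmetric distance of [7]. Lemma 3 is an analogue of the adjunction step of [5].

The estimates of [5] carry the exponent $(d-1)/(4d+2)$ and give nothing when $d=1$. On the line, trajectories cross, and a close pair with small relative velocity obstructs every particle that reaches it. A first-moment count gives about $\log\mu$ collisions in which two partners are already dynamically connected, so these cannot simply be discarded.

We therefore use dynamical clusters, in the spirit of [14], in place of the BBGKY hierarchy. We show that, with high probability, no cluster suffers more than one such defect (Sections 3 and 4). We then identify the limit through a hierarchy of avoidance probabilities, which are automatically bounded by 1 (Section 5).

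## 2. Reductions

**Removing the rod length.** In the variables $y_i$ of (2), the rods become points. Let these points cross instead of exchanging velocities; this does not change the empirical measure. Then (1) says that $|P(y_i,y_j,y_k)|\ge\varepsilon$ for all triples. At contact, the three velocities are reflected by $R_n$, with $n=P(y_i,y_j,y_k)/\varepsilon$.

We use the following theorem of Burago, Ferleger and Kononenko [15]. Suppose that finitely many closed convex sets $B_i$ in Euclidean space have a common point and satisfy

$$\operatorname{dist}\Big(y,\bigcap_{i\in I}B_i\Big)\le C\max_{i\in I}\operatorname{dist}(y,B_i)\quad\text{for all }y,\ I .$$

Then the number of collisions of a billiard trajectory outside these sets is bounded in terms of $C$ and the number of sets.

Our cylinders satisfy this condition. Indeed, if the maximum equals $d$, then $|y|\le C(\varepsilon+d)$ modulo the common axis of the cylinders in $I$, and $\varepsilon y/(\varepsilon+d)$ lies in their intersection. Let $K_0$ be the resulting bound for four particles. Grazing and simultaneous collisions occur only on a null set, as usual [16], so the flow is defined almost everywhere.

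**Compactifying time.** Apply the classical pseudo-conformal transformation

$$(t,y,v)\mapsto\Big(\frac t{1+t},\ \frac y{1+t},\ (1+t)v-y\Big),$$

which preserves phase volume and straight lines. Until Section 6, $(t,x,v)$ denote the new variables. The time interval is $[0,S]$, with $S=T/(1+T)$. The initial state is a Poisson process $\omega$ of intensity $\mu g_0$, where $g_0\le Me^{-\beta(x^2+v^2)}$. The probability that $\omega$ violates the constraint is $O(\mu^3\varepsilon^2)=o(1)$, so the conditioning is harmless.

A triple with positions $x$ and velocities $w$ now collides when $Px=\varepsilon(1-t)n$ and $n\cdot w+\varepsilon<0$. Its velocities become

$$w'=R_nw-2\varepsilon n .$$

Since $Q$ has degree three under scaling of velocities, the target equation becomes

$$\partial_tg+v\partial_xg=(1-t)Q(g).\tag{4}$$

A *line* $a$ is a free trajectory $x_a(t)$, with velocity $v_a$. The *gap* of two lines is $|v_a-v_b|$. The quantity

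$$\Delta(a,b,c)=x_a(v_b-v_c)+x_b(v_c-v_a)+x_c(v_a-v_b)$$

does not depend on time. We use the following elementary facts.

- Colliding particles are within $2\varepsilon$ of each other.
- Energy does not increase, since $|w'|^2=|w|^2+4\varepsilon(n\cdot w+\varepsilon)$.
- Translations, Galilean boosts, and the scalings $(1-t,x)\mapsto r(1-t,x)$ preserve the dynamics for $t<1$. Scalings do not change velocities.
- The function $|Px(t)|-\varepsilon(1-t)$ is convex along lines. Hence three lines emerging from a collision never touch again.

Lebesgue measure on triples of lines that collide at time $t$ and mean position $X$ is the flux

$$\sqrt3\,\varepsilon(1-t)(n\cdot w+\varepsilon)_-\,dt\,dX\,dn\,dw.\tag{5}$$

Since $(n\cdot w+\varepsilon)_-=(n\cdot w'+\varepsilon)_+$, a collision acts on triples of lines injectively and preserves their measure.

Suppose instead that two of the lines are fixed, with gap $u\ge4\varepsilon$. The equation $x_1(t)-x_2(t)=\varepsilon(1-t)(n_1-n_2)$ determines $t$ from $n$, with $|dt/dn|\le C\varepsilon/u$. So Lebesgue measure on the third line is at most

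$$C(1+|w|)\,\frac\varepsilon u\,dn\,dw_3.\tag{6}$$

The same bound holds for outgoing lines.

## 3. Trees

A *configuration* is a finite set of initial data satisfying the constraint. We run it in isolation. Its *clusters* at time $t$ are the classes of particles connected by collisions up to time $t$. Up to that time, each cluster has moved as it would in isolation.

A collision is a *3-merger*, a *2-merger*, or *internal*, according as its particles come from three, two, or one clusters. A configuration is *connected* if it becomes one cluster by time $S$. The first such time is its *birth*, and its *lines* are the free continuations of its trajectories after birth.

A *tree* is a connected configuration whose collisions up to birth are all 3-mergers. A single particle is a tree. Lines are *siblings* if they emerge from the same collision. We say that $A\cup B$ *extends* $A$ if, when $A$ is regarded as one cluster from time 0, the union becomes one cluster by time $S$ without a 2-merger.

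Put $\kappa=\beta/8$ and $m(A)=\sum_{i\in A}(1+v_i(0)^2)$. Define

$$\lambda=\sum_N\frac1{N!}(\mu g_0\,dx\,dv)^{\otimes N},\qquad\bar\lambda=\sum_N\frac1{N!}(\mu Me^{-\beta v^2}dx\,dv)^{\otimes N}.$$

The Mecke formula for Poisson processes reads

$$\mathbb E\sum_{A\subset\omega}H(A,\omega\setminus A)=\int\lambda(dA)\,\mathbb EH(A,\omega).$$

For a translation-invariant class $\mathcal A$, let $\|\mathcal A\|_\theta$ be its $e^{\theta m}\bar\lambda$-measure per unit length of translation. The expected number of subsets of $\omega$ in $\mathcal A$ is at most $C\|\mathcal A\|_0$.

A labelled tree with $k$ collisions has $N=2k+1$ particles. Fix its sequence of triples and its initial velocity vector $V_0$. At each merger, (5) trades two relative translations of clusters for a time and a normal. This gives the *tree coordinates*

$$\mu^Ndx\,dV_0=\mu\,dX\,dV_0\prod_{j=1}^k(1-t_j)(n_j\cdot w_j+\varepsilon)_-\,dt_j\,dn_j,\tag{7}$$

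where $X$ is an overall translation and $w_j$ is the $j$-th incoming velocity triple.

**Lemma 1.** If $c_\beta$ is small enough, the following hold, with $C$ depending only on $\beta$.

(a) Restrict $e^{3\kappa m}\bar\lambda$, per unit length, to trees with $k$ collisions. Its image under the velocity vector $V$ of the lines is at most $CM\mu\,2^{-k}\gamma^{\otimes(2k+1)}$, where $\gamma$ is the probability measure proportional to $e^{-\beta v^2/2}dv$. Requiring two collisions within time $h$ of each other gives an extra factor $k^2h/S$.

(b) For every configuration $A$,
$$\int\mathbf 1\{A\cup B\text{ extends }A\}\,e^{3\kappa m(B)}\,\bar\lambda(dB)\le2e^{\kappa m(A)}.$$

*Proof.* (a) For fixed triples and normals, $V_0\mapsto V$ is an affine isometry. Since energy does not increase,

$$e^{3\kappa m-\beta|V_0|^2}\le C^Ne^{-\kappa m}e^{-\beta|V|^2/2}.$$

Bound each flux factor by $\sum(1+|v_i'|)$, summed over its outgoing triple. On the set $p\le m<p+1$, the sum of this over all triples is at most $C(p+1)^3$. Fix $V$ and sum over the triples and normals, earliest collision first. The ordered times contribute $S^k/k!$, and $\sum_pe^{-\kappa p}(p+1)^{3k}\le C^{k+1}(3k)!$. The total factor is at most

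$$\mu M^{2k+1}C^{k+1}S^k\frac{(3k)!}{k!\,(2k)!}\le CM\mu\,(C'M^2S)^k .$$

The last assertion follows from the volume of the corresponding part of the time simplex.

(b) If there are $k$ mergers, then $|B|=2k$. By (5), the times and normals replace all the positions of $B$. Internal collisions are determined by earlier parameters and do not increase energy. Fix the initial velocities and sum over the triples and normals, latest merger first. On the set $p\le m(B)<p+1$, each merger costs at most $C(m(A)+p+1)^3$. The same computation bounds the $k$-th term by $(CM^2S)^ke^{\kappa m(A)}$. ∎

Set $L=(\log\mu)^2$. From now on $U\lesssim U'$ means $U\le CL^CU'$, with $C$ depending on $\beta,M,S$, and $\mu$ is large. A connected configuration with $m\le L$ has cardinality, velocities and diameter $\lesssim1$. In the rest of this section and in Section 4, all velocity integrals are over $|w|\lesssim1$.

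A *shape* is a tree with a marked line $*$, modulo translations and boosts, that has a representative with $m\le L$. In the density of $e^{\theta m}\bar\lambda$, replace $\sum v_i^2$ by its minimum over boosts. This gives a larger, invariant measure, which we write as

$$\mu\,\sigma_\theta(d\,\text{shape})\,dx_*\,dv_* .$$

Integrating over mean velocities of size at most $L^{-1/2}$ shows that $\sigma_\theta(\mathcal B)\lesssim\mu^{-1}\|\mathcal B\|_\theta$. Write $\sigma=\sigma_{2\kappa}$.

**Lemma 2.** The measure $\sigma$ has mass $\lesssim1$. Let $s\ge\varepsilon$, $z\in\mathbb R$ and $|t'|\le2$. Each of the following sets of shapes has the stated $\sigma$-measure.

(a) Two lines satisfy $|v_a-v_b-z|\le s$: measure $\lesssim s$. This improves to $\lesssim sh$ if two collisions also occur within time $h$.

(b) Two lines satisfy $|x_a(t')-x_b(t')-z|\le s$: measure $\lesssim s$.

(c) Two non-sibling lines have gap at most $s$ and come within distance $s$ during $[0,1]$: measure $\lesssim s^2$.

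(d) Three lines, not all siblings, satisfy $|\Delta|\le s$: measure $\lesssim s$.

*Proof.* The mass bound and (a) follow from Lemma 1(a), even for $\sigma_{3\kappa}$.

Trees with $m>L$ have $\|\cdot\|_{2\kappa}\le C\mu e^{-\kappa L}$, which is negligible. In any other tree, consider the first merger after which all the lines in question exist and belong to one cluster. By Lemma 1(b), it suffices to bound $\mu^{-1}\|\cdot\|_{3\kappa}$ for the tree born at this merger. By (5), that measure is

$$\lesssim\sigma_{3\kappa}^{\otimes3}\,dt\,dn\,dw,$$

where the three incoming lines are marked. Call the unmarked lines of these three trees *old*. Each line $\ell$ of the new tree satisfies

$$x_\ell(t')=X+\xi_\ell+d_\ell t'+(t'-t)\,r_\ell\cdot w+O(\varepsilon),\qquad v_\ell=d_\ell+r_\ell\cdot w+O(\varepsilon).\tag{8}$$

For an old line of the $k$-th tree, $\xi_\ell+d_\ell t'=x_\ell(t')-x_*(t')$ depends only on the shape, and $r_\ell=e_k$. For the $k$-th outgoing line, $\xi_\ell=d_\ell=0$ and $r_\ell=R_ne_k$.

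The vectors $e_k$ and $R_ne_k$ form two equilateral triangles inscribed in one circle. Put $\phi(n)=\min_{k,l}|R_ne_k-e_l|$. Rotating $n$ by $\vartheta$ rotates the second triangle by $2\vartheta$, so $|\{\phi\le r\}|\le Cr$.

If $a$ is old and $b\neq a$, part (a) shows that $\{|d_a-d_b|\le r\}$ has measure $\lesssim r$. We repeatedly use one consequence of such bounds: if $\{Z\le r\}$ has measure $\lesssim r$ for all $r$, and the total mass is $\lesssim1$, then $\int\min(1,s/Z)\lesssim s$.

(b) The two lines are not old lines of the same tree. So the expression has $w$-gradient of size $\gtrsim\phi|t'-t|$. Integrate in $w$, $t$ and $n$.

(c) At least one line is old. The velocity condition restricts $w$ to measure $\lesssim\min(1,s/\phi)$. The lines are within $2s$ at time $t$, which by (8) restricts $t$ to measure $\lesssim\min(1,s/|d_a-d_b|)$. Integrating over $n$ and the shapes gives $s^2$.

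(d) Evaluate $\Delta$ at time $t$. Up to an error $\lesssim\varepsilon$, it is affine in $t$ with slope $J\cdot w$, where

$$J=(d_c-d_b)r_a+(d_a-d_c)r_b+(d_b-d_a)r_c.\tag{9}$$

If $a,b$ are old lines of one tree, then $J=(d_a-d_b)(r_a-r_c)$. If no two lines are of this kind, name an old line $a$. Then $r_a,r_b,r_c$ span a triangle of area $\gtrsim\phi$, because two of them belong to the same equilateral triangle. In both cases $|J|\gtrsim\phi\,|d_a-d_b|$. Integrate successively in $t$, $w$, $n$ and the shapes. ∎

## 4. At most one defect per cluster

Set

$$\eta=\mu^{-1/50},\qquad u_0=\eta/\mu,\qquad h=\mu^{-1/2}.$$

A tree is *regular* if $m\le L$, all gaps between its lines are at least $u_0$, and $|\Delta|\ge u_0$ for every three lines that are not all siblings. A collision requires $|\Delta|\lesssim\varepsilon$, so a regular tree has no internal collision after birth. By Lemmas 1 and 2,

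$$\|\text{irregular trees}\|_0\lesssim\mu u_0=\eta.\tag{10}$$

A *seed* is a configuration born in a 2-merger of regular trees $A$ and $B$. Say that $A$ supplies the lines $a,b$, with gap $u$, and $B$ supplies a line of velocity $w_3$. By (6), the measure $e^{2\kappa m}\bar\lambda$ on seeds, per unit length, is

$$\lesssim u^{-1}\,\sigma(dA)\,\sigma(dB)\,dv_a\,dw_3\,dn.\tag{11}$$

Its mass is $\lesssim1$ by Lemma 2(a). Call a connected configuration *defective* if it is a seed or extends one. Lemma 1(b) gives

$$\|\text{defective configurations}\|_\kappa\lesssim1.\tag{12}$$

In particular, those with $m>L$ are negligible.

A defective configuration is *regular* if $m\le L$ and its isolated motion from birth to time $S$ has two properties:

- all gaps stay at least $\eta$;
- there are at most $K_0$ further collisions, all within time $h$ of birth.

**Lemma 3.** Fix a regular tree or regular defective configuration $D$, and consider its lines after its last collision. Assume that their gaps are at least $\eta$. Assume that $j\in\{1,2\}$ of them pass through a point $(t_0,X)$, while the others are at distance at least $\eta^2$ from $X$ at time $t_0$.

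Let these $j$ lines collide with the marked lines of $3-j$ regular trees, at time $t_0$ if $j=1$. The parameters are the shapes, the velocities of the marked lines, and $n$. Outside a set of parameters of product measure $\lesssim\eta^{1/2}$, the resulting lines have gaps at least $\eta$ and no further collision up to time $S$.

*Proof.* The incoming and outgoing lines pass within $h$ of $X$ at time $t_0$. Call all other lines old.

Let $w$ be the incoming velocity triple. Up to $O(\varepsilon)$, each outgoing velocity, and each difference of two, is a constant plus a sinusoid in twice the angle of $n$, with amplitude comparable to $|Pw|$. Also $\int|Pw|^{-1/2}dw_3\lesssim1$. Hence:

> (★) Confining such a quantity to an interval of length $s\ge\varepsilon$ that does not depend on $n$ costs measure $\lesssim s^{1/2}$.

By Lemma 2(a), we may assume that all gaps involving an old line of an attached tree are at least $\eta$. By (★), we may assume this for the remaining gaps. By Lemma 2(b), we may assume that the lines of each attached tree are pairwise $\eta^2$ apart at time $t_0$.

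Suppose that three resulting lines collide at time $t'$. They are not all outgoing, and not all old lines of one original cluster. If they include an outgoing line, or two old lines of one attached tree, then $|t'-t_0|\ge\eta^3$. There are four cases.

*Two lines are outgoing.* At time $t'$ they are at least $\eta^4-2h>2\varepsilon$ apart, which is impossible.

*One line is outgoing.* Varying $n$ translates the old lines by $O(h)$, and moves their crossing point by $\lesssim h/\eta$. So the outgoing velocity lies in an interval of length $\lesssim h/\eta^4$ independent of $n$. Apply (★).

*All lines are old, and some attached tree supplies exactly one, $\ell$.* Freeze every parameter except the shape of that tree. The other two lines cross at a fixed time $t''$, and $|t'-t''|\le2\varepsilon/\eta$. Thus $x_\ell(t'')-x_*(t'')$ lies in a fixed interval of length $\lesssim\varepsilon/\eta$. Apply Lemma 2(b).

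*Two old lines come from an attached tree and one from $D$.* The first two cross at a time $t''$ determined by their shape, with $|t''-t_0|\ge\eta^3/2$. Up to $O(h)$, their crossing position is affine in $v_*$ with slope $t''-t_0$. So $v_*$ lies in an interval of length $\lesssim h/\eta^3$. ∎

**Lemma 4.** $\|\text{irregular seeds}\|_0\lesssim\eta^{1/4}$.

*Proof.* **Case 1: $a,b$ are not siblings.** By Lemma 2(c) and a dyadic sum, the part of (11) with $u\le\eta^{1/4}$ has mass $\lesssim\eta^{1/4}$. On the rest, $u^{-1}\le\eta^{-1/4}$.

Let $(t_0,X)$ be the crossing point of $a$ and $b$. Every other line $c$ of $A$ satisfies $|\Delta(a,b,c)|=u\,|x_c(t_0)-X|$. By Lemma 2(a) and (d), the hypotheses of Lemma 3 hold for $D=A$ outside $\sigma$-measure $\lesssim\eta$. The irregular seeds therefore have mass $\lesssim\eta^{-1/4}(\eta+\eta^{1/2})$.

**Case 2: $a,b$ are siblings.** They were created at most $4\varepsilon/u_0<h$ before the 2-merger. By Lemma 2(a), discarding the trees $A$ with two collisions within time $h$ costs $\lesssim h$ in (11). We may therefore assume that $a,b$ were created at the birth of $A$.

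The seed then consists of four trees whose marked particles undergo two successive collisions. Let $(t,X)$ locate the first collision, let $n,n'$ be the two normals, and let $(w,w_4)\in\mathbb R^3\times\mathbb R$ be the marked velocities. By (5) and (6), Lebesgue measure on the four marked lines is

$$\lesssim\varepsilon^2\,\frac{|Pw|}{u}\,\mathbf 1\{u\ge u_0\}\,dt\,dX\,dn\,dn'\,dw\,dw_4.\tag{13}$$

The measure on seeds is at most $\mu^4\sigma^{\otimes4}$ times this, and $\mu^4\varepsilon^2=1/3$. Up to $O(\varepsilon)$, $u$ is the modulus of a sinusoid of amplitude $\sqrt2|Pw|$. Hence

$$\int_{\mathbb S}\frac{|Pw|}{u}\,\mathbf 1\{u\ge u_0\}\,dn\lesssim1.\tag{14}$$

*The four-body encounter.* After the second collision, let these four particles move in isolation for all times less than 1. They have at most $K_0$ more collisions. Consecutive collisions involve different triples, so they share exactly one pair.

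Suppose that a gap smaller than $\eta$ is present after collision number $i\ge2$, and take the first such $i$. Between collisions $i-1$ and $i$, their shared pair has gap at least $u_0$. Apply (13) and (14) backward in time to these two collisions. The four velocities after collision $i$ then have density $\lesssim\varepsilon^2$ per unit length of translation. Collisions preserve Lebesgue measure on lines, and there are boundedly many sequences of triples. So these seeds have mass $\lesssim\eta$, and we discard them.

In the remaining seeds the encounter lasts $O(\varepsilon/u_0)$. All its lines pass within $h$ of $X$ at time $t$.

*The other lines.* Call the unmarked lines of the four trees old. By Lemma 2, at cost $\lesssim\eta$ we may assume that:

- every gap involving an old line is at least $\eta$;
- the lines of each tree are pairwise $\eta^2$ apart at time $t$;
- within each tree, $|\Delta|\ge\eta$ for any three lines that are not all siblings.

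It remains to exclude a further collision involving an old line. Three old lines of one tree cannot collide, because $A$ and $B$ are regular. An old line cannot meet an encounter particle before time $t+\eta^3$. From then on, the encounter particles move on their final lines and are more than $2\varepsilon$ apart. If some tree supplies exactly one old line, Lemma 2(b) applies as in the third case of Lemma 3.

The only other possibility is a collision of two old lines $a',b'$ of one tree with a final encounter line $c$. The lines $a',b'$ are not siblings, since siblings with gap at least $\eta$ have separated by time $t+\eta^3$. So $|\Delta(a',b',*)|\ge\eta$, where $*$ is the marked line of their tree. The collision requires $|\Delta(a',b',c)|\lesssim\varepsilon$, and therefore

$$\big|\Delta(a',b',*)+(v_c-v_*)\big(x_{b'}(t)-x_{a'}(t)\big)\big|\lesssim h .$$

This forces $|v_c-v_*|\gtrsim\eta$. By scaling symmetry, $v_c$ depends on $(w,w_4,n,n')$ but not on $t$. The expression is thus affine in $t$ with slope $\gtrsim\eta^2$. It confines $t$ to an interval of length $\lesssim h/\eta^2$, and (13) and (14) finish the proof. ∎

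**Proposition 5.** With probability tending to 1, every cluster of $\omega$, at every time up to $S$, is a regular tree or a regular defective configuration.

*Proof.* The first cluster to violate this is a single particle or is born in a merger of regular clusters. It suffices to show that $\|\cdot\|_0\to0$ for each possibility.

1. Irregular trees and irregular seeds are covered by (10) and Lemma 4.

2. For a 3-merger of a defective $D$ with two trees, the measure is $\lesssim\bar\lambda(dD)\,\sigma^{\otimes2}\,dt_0\,dw_2\,dw_3\,dn$. Discard the times $t_0$ within $h$ of the birth of $D$, and those at which two of its final lines are within $\eta^2$. These times have measure $\lesssim\eta$. Lemma 3 and (12) bound the irregular outcomes by $\lesssim\eta^{1/2}$.

3. All 3-mergers with at least two defective clusters have mass $\lesssim\mu\varepsilon$, by (5) and (12).

4. For 2-mergers involving a defective cluster, use (6) and (12). The mass is $\lesssim\mu\varepsilon/\eta$ if a defective cluster supplies the pair. If a tree supplies it, the mass is $\lesssim\mu\varepsilon\int_{u\ge u_0}u^{-1}d\sigma\lesssim\mu\varepsilon$. ∎

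## 5. Identification of the limit

Let $\nu_t^\varepsilon$ be $\mu^{-1}\lambda$, restricted to trees born by time $t$ that have no internal collision up to time $t$. We write it in the coordinates (7).

For every $\varepsilon\ge0$, these coordinates define polygonal paths by performing only the prescribed collisions. Define $\nu_t$ by setting $\varepsilon=0$ in the density and dropping the condition that no other collision occurs. Define $\nu_t^x$ by marking a particle, using its position at time $t$ as the translation coordinate, and fixing that position to be $x$. The proof of Lemma 1(a) applies to these measures as well.

A finite family $\Gamma$ of polygonal paths is *generic* if its segments have pairwise distinct velocities. Write $\Gamma^\varepsilon\to\Gamma$ if the break times agree and the positions and velocities differ by $O(\varepsilon)$. For fixed tree coordinates, the paths converge in this sense.

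**Lemma 6.** (a) For $\nu_t$-almost every tree, the paths are generic, and three paths meet only at prescribed collisions.

(b) Let $\Gamma$ be generic and $\gamma\in\Gamma$. For almost every $s$, and $(\nu_s^{\gamma(s)})^{\otimes2}$-almost every $(B_1,B_2)$, the union $\Gamma\cup B_1\cup B_2$ is generic. Its only triple meeting up to time $s$, apart from those within $\Gamma$, $B_1$ or $B_2$, is the prescribed one.

*Proof.* Use induction on the mergers for (a). The inductive step also proves (b). Apply (8), with $\varepsilon=0$, to all segments of the three families, including past ones.

For almost every $n$, different vectors $r_\ell$ have a nonzero difference with coordinate sum zero. So velocities remain distinct for almost every $(w_2,w_3)$.

Now take three segments that are not all in one family and not all incident to the prescribed meeting. We claim that $J\ne0$ in (9), almost everywhere. If two segments lie in one family, this follows from genericity. Otherwise the $r_\ell$ are affinely independent, and $J=0$ requires $d_a=d_b=d_c\neq0$. The three segments then lie in three different families. This is a null event, because a relative velocity in a tree is a nonzero linear function of that tree's $V_0$.

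The coordinates of $J$ sum to zero, so $J\cdot w\ne0$ for almost every $(w_2,w_3)$. Hence $\Delta\neq0$ for almost every meeting time. ∎

Consequently, for almost every choice of coordinates, there are no additional contacts once $\varepsilon$ is small. Near a prescribed collision this uses the convexity noted in Section 2.

For a family $\Gamma$, a *contact with $\omega$* is a triple with $|Px(s)|\le\varepsilon(1-s)$ that contains both a path of $\Gamma$ and a particle of $\omega$. Here $\omega$ moves without seeing $\Gamma$. Let $p_t^\varepsilon(\Gamma)$ be the probability that $\omega$ is a configuration and has no contact with $\Gamma$ during $[0,t]$.

For $B=B_1\cup B_2$, define

$$K_s(\Gamma;dB)=\frac{1-s}2\sum_{\gamma\in\Gamma}\Big(\int_{\mathbb S}(n\cdot w)_-\,dn\Big)\,\nu_s^{\gamma(s)}(dB_1)\,\nu_s^{\gamma(s)}(dB_2),$$

where $w$ consists of $\dot\gamma(s)$ and the two marked velocities.

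**Lemma 7.** If $\Gamma$ is generic and $\Gamma^\varepsilon\to\Gamma$, then $p_t^\varepsilon(\Gamma^\varepsilon)$ converges to a limit $p_t(\Gamma)$. This limit satisfies

$$p_t(\Gamma)=1-\int_0^tds\int K_s(\Gamma;dB)\,p_s(\Gamma\cup B),\qquad p_t(\Gamma)=\prod_{\gamma\in\Gamma}p_t(\gamma).\tag{15}$$

*Proof.* Classify the first contact, on the event of Proposition 5. Constants may now depend on $\Gamma$. A contact at time zero has probability $O(\mu\varepsilon)$. By (5), (6), (12) and Lemma 2(a), the following contacts also have expected number $o(1)$:

- two paths of $\Gamma^\varepsilon$ and a particle of a regular cluster: $\lesssim\mu\varepsilon$;
- one path and two particles of the same regular cluster: $\lesssim\mu\varepsilon+\varepsilon/\eta$;
- one path and two regular clusters, at least one defective: $\lesssim\mu\varepsilon$.

In the remaining case, the first contact occurs at some time $s$, between one path and two different tree clusters $B_1,B_2$. Apply the Mecke formula to $B_1$ and $B_2$. The condition on the rest of $\omega$ is exactly that it has no earlier contact with $\Gamma^\varepsilon\cup B_1\cup B_2$. Simultaneous contacts contribute $o(1)$, by absolute continuity and Lemma 6. Using (5), we get

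$$p_t^\varepsilon(\Gamma^\varepsilon)=1-\int_0^tds\int K_s^\varepsilon(\Gamma^\varepsilon;dB)\,p_s^\varepsilon(\Gamma^\varepsilon\cup B)+o(1).\tag{16}$$

The kernel $K^\varepsilon$ uses $\nu^\varepsilon$ and the flux $(n\cdot w+\varepsilon)_-$. It places the marked particles at $\gamma^\varepsilon(s)+\varepsilon(1-s)(n_k-n_1)$ for $k=2,3$, and forbids earlier contacts between the three families. By Lemma 6 and continuity of $g_0$, its density converges almost everywhere to that of $K$. The error in (16) is uniformly bounded, since the main term can be taken to count only unique first contacts.

For a general family put $m(\Gamma)=\sup_s\sum_\gamma(1+\dot\gamma(s)^2)$. Lemma 1(a) gives, uniformly in $\varepsilon\ge0$,

$$\int K_s^\varepsilon(\Gamma;dB)\,e^{2\kappa m(B)}\le C_\beta M^2\,m(\Gamma).$$

In a $j$-fold iteration, the factors $m(\cdot)$ have product at most $\bar m^j\le j!\,\kappa^{-j}e^{\kappa\bar m}$, where $\bar m$ is $m(\Gamma)$ plus the sum of the added $m(B)$. The ordered times contribute $S^j/j!$. After decreasing $c_\beta$, the $j$-fold iterated kernel therefore has mass at most

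$$2^{-j}e^{\kappa m(\Gamma)}.\tag{17}$$

Iterate (16) $j$ times. The exponential moments give uniform tails, so dominated convergence applies to the explicit terms and to the errors. Since $0\le p^\varepsilon\le1$, the remainder is bounded by (17). Letting $j\to\infty$ proves convergence and the first identity in (15).

For the second identity, put $E_t(\Gamma,\Gamma')=p_t(\Gamma\cup\Gamma')-p_t(\Gamma)p_t(\Gamma')$. The kernel is additive in $\Gamma$, so

$$E_t(\Gamma,\Gamma')=-\int_0^tds\Big[\int K_s(\Gamma;dB)E_s(\Gamma\cup B,\Gamma')+\int K_s(\Gamma';dB)E_s(\Gamma,\Gamma'\cup B)\Big].$$

Since $|E|\le1$, iteration and (17) give $E=0$. ∎

## 6. Proof of the theorem

**The limiting density.** Let $g(t,x,\cdot)$ be the density of the marked velocity under $p_t\nu_t^x$. The marked particle started at a point $x_0$ with $|x-x_0|^2\le m$, so $e^{-\beta x_0^2}\le e^{\kappa m-\kappa x^2/2}$. Lemma 1(a) gives

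$$0\le g(t,x,v)\le Ce^{-\kappa x^2/2-\beta v^2/2}.$$

**Law of large numbers.** For bounded continuous $\varphi$, put $\Phi(A)=\sum_{i\in A}\varphi(x_i(t),v_i(t))$. Let $Z=\mu^{-1}\sum_A\Phi(A)$, summed over the clusters at time $t$ that are trees without internal collisions. By Proposition 5 and (12), $Z$ differs from the empirical average by $o(1)$ in probability. The Mecke formula gives

$$\mathbb EZ=\int\Phi\,p_t^\varepsilon\,d\nu_t^\varepsilon,$$

$$\mathbb EZ^2=O(\mu^{-1})+\iint\mathbf 1\{A,A'\text{ have no contact}\}\,\Phi(A)\Phi(A')\,p_t^\varepsilon(A\cup A')\,d\nu_t^\varepsilon\,d\nu_t^\varepsilon .$$

The indicator tends to 1 for almost every relative translation. By Lemmas 1, 6 and 7, these moments tend to $\iint g\varphi$ and its square. Thus $Z\to\iint g(t)\varphi$ in probability.

**The equation.** By (15),

$$\frac{d}{dt}p_t(A)=-p_t(A)\sum_{i\in A}\Lambda(t,x_i,v_i),$$

where

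$$\Lambda(t,x,w_1)=\frac{1-t}2\int(n\cdot w)_-\,g(t,x,w_2)\,g(t,x,w_3)\,dn\,dw_2\,dw_3 .$$

Take $\varphi\in C_c^1$. For each tree, write $p_t\Phi$ as its value at birth plus the integral of its derivative. Integrate against $\nu_t$. Single particles give the initial datum, and the derivative of $\Phi$ gives the transport term. By (7) and (15), the other births give

$$\frac16\int_0^t(1-s)\,ds\int dx\,dn\int(n\cdot w)_-\,\Phi(\text{merged tree})\prod_{k=1}^3p_s(A_k)\,\nu_s^x(dA_k).$$

The derivative of $p$ gives, after symmetrization, minus the same expression with $\Phi(A_1)+\Phi(A_2)+\Phi(A_3)$ in place of $\Phi(\text{merged tree})$. The unmarked particles cancel, leaving

$$\frac16\int_0^t(1-s)\,ds\int(n\cdot w)_-\prod_{k=1}^3g(s,x,w_k)\sum_{k=1}^3\big[\varphi(x,(R_nw)_k)-\varphi(x,w_k)\big]\,dx\,dn\,dw .$$

The substitution $(w,n)\mapsto(R_nw,-n)$ shows that this equals $\int_0^t(1-s)\iint Q(g)\varphi\,ds$. So $g$ solves (4).

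**Uniqueness.** Let $|g|_b=\|e^{bv^2}g\|_\infty$. Suppose that $g,\tilde g$ are solutions bounded in $|\cdot|_{b_0}$. For $b_0/2\le b'<b\le b_0$, the identity $|R_nw|=|w|$ gives

$$|Q(g)-Q(\tilde g)|_{b'}\le C(b-b')^{-1/2}|g-\tilde g|_b .$$

Iterating Duhamel's formula $k$ times with equal steps in $b$ bounds $|g-\tilde g|_{b_0/2}$ by $C^{k+1}k^{k/2}/k!$, which tends to 0. Undoing the pseudo-conformal transformation proves part 1, and the law of large numbers for the points $(y_i,v_i)$.

**Return to rods.** We now use the original variables. Relation (2) holds at every time. The spatial distribution function of $f(t)$ is continuous, so the empirical distribution functions converge to it uniformly, in probability. Hence $\max_i|q_i-q_{f(t)}(y_i)|\to0$ in probability, which proves part 3.

Finally, let $\rho_f=\int f\,dv$ and $j_f=\int vf\,dv$. Since $\int Q(f)\,dv=0$, the function $q_f$ is Lipschitz, with $\partial_yq_f=1+\alpha\rho_f$ and $\partial_tq_f=-\alpha j_f$. At corresponding points,

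$$f=\frac F{1-\alpha\rho},\qquad dy=(1-\alpha\rho)\,dq,\qquad(\partial_t+v\partial_y)q_f=\frac{v-\alpha j}{1-\alpha\rho}.$$

Test the equation for $f$ against $\psi(t,q_f(t,y),v)$. Since $Q$ is cubic, $Q(f)\,dy=(1-\alpha\rho)^{-2}Q(F)\,dq$, and we obtain (3). This proves part 2. ∎
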